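\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\acc}{acc}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cube}[1]{\{-1,1\}^{#1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\prg}{\textsf{PRG}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\Head}{\mathsf{Head}}

\title{\textbf{Fooling Majorities of Halfspaces}}
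\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit pseudorandom generator that $\delta$-fools every $k$-out-of-$m$ threshold of halfspaces over $\cube n$ with seed length $O(\log n)+\poly(\log m,1/\delta)$. The seed length does not depend on $k$. In particular, the generator fools majorities of arbitrary halfspaces, which answers a question of Qin, Yao, Zhao, and Zhou. It also fools majorities of constant-depth circuits of halfspaces, and it extends to Gaussian space.

The proof starts from Wunderlich's recent lower bound for inner product against randomized $\mathsf{PP}$ protocols. That bound gives only polynomially small correlation, which is too weak for the usual hybrid argument. We show that any polynomially small correlation with inner product suffices to construct a generator. The main ingredient is a matrix identity that computes $\poly(\ell)$ copies of one $\ell$-bit inner product at an amortized cost of $\ell^{\eta}$ per copy, for any constant $\eta>0$.
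\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{pseudorandom generator} (\prg) stretches a short random seed into a long string that a given class of tests cannot tell from uniform. Running through all seeds then estimates the acceptance probability of any test in the class deterministically. Unconditional generators with polylogarithmic seed length are known for only a few classes of circuits.

Halfspaces are among the best understood of these classes \cite{DGJ+10,MZ13,GKM18}. For functions of $m$ halfspaces, the main issue is how the seed length grows with $m$. It is nearly linear in $m$ for general monotone functions \cite{GOWZ10}. For intersections, a sequence of works \cite{HKM13,ST17,CDS19,OST22} brought the dependence down to $\poly(\log m)$.

Qin, Yao, Zhao, and Zhou \cite{QYZZ26} took the next step with \emph{$k$-out-of-$m$ thresholds of halfspaces}, which accept when at least $k$ of $m$ given halfspaces do. Their seed length is $\poly(\kappa,\log m,1/\delta)\cdot\log n$, where $\kappa=\min\{k,m-k+1\}$. It is polylogarithmic in $m$ when the top gate is close to an \textsf{AND} or an \textsf{OR}. They also proved that the anticoncentration bound in their analysis must grow linearly with $\kappa$, and they left the following question open.
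\begin{quote}\itshape
Can a majority of $m$ halfspaces be fooled with a seed whose length is polylogarithmic in $m$?
\end{quote}
Majorities of halfspaces form the circuit class $\mathsf{MAJ}\circ\mathsf{THR}$, which contains all depth-two majority circuits. Unlike polytopes, these functions can be extremely sensitive to noise: a majority of $O(n)$ halfspaces computes parity. To our knowledge, no generator with seed length $o(n)$ was known even for majorities of $n^2$ halfspaces.

In this work, we answer the question affirmatively.

\subsection{Main Results}

\begin{theorem}[special case of Theorem~\ref{thm:main}]\label{thm:intro-main}
There is an explicit \prg{} that $\delta$-fools all $k$-out-of-$m$ thresholds of halfspaces over $\cube n$, for all $k$ simultaneously, with seed length
\[
O(\log n)+\left(\frac{\log m}{\delta}\right)^{O(1)}.
\]
\end{theorem}

The halfspaces may have arbitrary real weights. The dependence on $n$ is optimal up to a constant factor. The exponent $O(1)$ is an absolute constant, but it is enormous, and the bound of \cite{QYZZ26} remains better in $m$ and $\delta$ when $\kappa$ is small.

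The same construction handles a weighted top gate and intermediate layers of \textsf{AND} and \textsf{OR} gates.

\begin{theorem}[Theorem~\ref{thm:main} and Corollary~\ref{cor:gauss}, informal]\label{thm:intro-circuits}
Consider threshold gates of total integer weight $W$ applied to constant-depth circuits of size $m$ over halfspaces. This class is $\delta$-fooled by an explicit \prg{} with seed length $O(\log n)+\poly(\log(mW),1/\delta)$, both over $\cube n$ and under the Gaussian distribution.
\end{theorem}

A symmetric function is an \textsf{OR} of \textsf{AND}s of halfspaces. So the class includes majorities of parities, majorities of symmetric gates, and sparse polynomial threshold functions of quasipolynomial weight. Enumerating the seeds estimates the acceptance probability of any polynomial-size $\mathsf{MAJ}\circ\mathsf{AC}^0\circ\mathsf{THR}$ circuit to within $1/\poly(\log n)$, in deterministic quasipolynomial time.

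Both theorems come from a general conversion of hardness into randomness. For a function $f$, let $\cor_\ell(f)$ be the best correlation with $\ell$-bit inner product that two parties can achieve by each writing down part of an input to $f$ (Definition~\ref{def:cor}).

\begin{theorem}[Theorem~\ref{thm:transfer}, informal]\label{thm:intro-transfer}
For every constant $\eta>0$ and all $\ell,n\ge2$, there is an explicit generator with seed length $\poly(\ell)\cdot\log^2 n$ that fools every function $f:\cube n\to[0,1]$ with error
\[
O(\ell^{\eta}\log^2 n)\cdot\bigl(\cor_\ell(f)+2^{-\ell}\bigr).
\]
\end{theorem}

Thus a correlation bound of $\ell^{-\gamma}$, for any $\gamma>0$, yields a polylogarithmic seed. In contrast, the Nisan--Wigderson analysis \cite{NW94} needs correlation below the reciprocal of the \emph{output} length.

The proof of Theorem~\ref{thm:intro-transfer} is elementary and self-contained. Theorems~\ref{thm:intro-main} and~\ref{thm:intro-circuits} also use one deep result as a black box: a lower bound of Wunderlich \cite{Wun26}, stated below as Theorem~\ref{thm:wun}. That result is a recent preprint, and its proof rests in turn on OpenAI's work on the asymptotic spectrum of tensors \cite{Ope26}.

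\subsection{Proof Overview}

We use no smooth approximation of the top gate, and so we need no anticoncentration for it. We treat the circuit as a communication protocol instead.

\subsubsection{Hardness and the Hybrid Argument}

Split the input coordinates between Alice and Bob in any way. Each halfspace has a cheap randomized protocol. Hence a threshold of halfspaces is, with high probability, the sign of an integer matrix of small rank and small entries. Wunderlich's theorem, together with a standard amplification, then gives
\[
\cor_\ell(f)\le \poly(\log m,\log\ell)\cdot \ell^{-1/10}.
\]
This cannot be improved beyond $\ell^{-1/2}$, since a suitable threshold of the halfspaces $x_i\wedge y_i$ has correlation $\Omega(\ell^{-1/2})$ with inner product.

Our generator is the recursion of Impagliazzo, Nisan, and Wigderson \cite{INW94}, with a particular expander. A seed is viewed as a matrix $X$ over $\F_2$, and it is expanded to the pair $(X,X+M)$, where $M$ is a random matrix of low rank. There are $\log n$ levels. On each level Alice holds all left children and Bob holds all right children. We need to show that the test cannot tell whether the differences $M$ have low rank or are uniform.

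The natural approach is to raise the rank one unit at a time. A test that distinguishes rank $R$ from rank $R+1$ predicts an inner product of length $\ell\le R$. However, doubling the rank then takes at least $\ell$ steps, and the best error one can hope for in each step is $\ell^{-1/2}$. The resulting bound is vacuous.

\subsubsection{Raising the Rank by Many Units at Once}

\paragraph{An amortized identity.}
We construct matrices over $\F_2$, depending linearly on $x$ or on $y$, such that
\begin{equation}\label{eq:intro-identity}
A(x)B(y)+B'(y)A'(x)=\ip{x,y}\cdot I_s .
\end{equation}
Here $s=\poly(\ell)$, and the two inner dimensions add up to only $r=O(s\,\ell^{\eta})$. With the first product alone, the inner dimension would have to be $s\ell$. The saving comes from allowing both orders.

Given \eqref{eq:intro-identity}, Alice and Bob can use shared randomness to produce a pair whose difference is a random sum of $R+s\ip{x,y}$ rank-one matrices, for any $R\ge r$. So a single inner product pays for $s$ units of rank. Passing from rank $r$ to rank $2r$ now takes $O(\ell^\eta)$ steps, and the total error is small as soon as $\eta<1/10$. Moreover, one pair $(x,y)$ produces any number of independent samples, so the number of nodes on a level does not enter the error.

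\paragraph{Constructing the identity.}
The anticommutation relation of the exterior algebra is an identity of the form \eqref{eq:intro-identity} with $r=O(s)$, but its size $s$ is exponential in $\ell$. To obtain polynomial size, we use it in a constant dimension $p$ and take Kronecker powers. Doing this directly costs about $\sqrt\ell$ per copy, because a typical term has half of its factors in each order.

We avoid that loss by using several layers of the exterior algebra together. Each layer gives a different tradeoff between the inner dimensions of the two orders. Telescoping along $O(\log p)$ layers writes the identity as a sum of $O(\log p)$ terms. For every term, the \emph{product} of its costs in the two orders is bounded by a constant. This property is preserved under Kronecker products, so each term of the power is cheap in at least one order.

\paragraph{Reducing the dimension.}
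The steps above give a seed that is polylogarithmic in $n$. To reach $O(\log n)$, we first hash the coordinates into $\poly(m/\delta)$ buckets, following \cite{MZ13,GOWZ10}. We then apply our generator to the seeds of the buckets.

\subsection{Related Work}

Table~\ref{tab:prior} lists the closest generators. Other results on threshold circuits apply only at small polynomial sizes. Kabanets, Koroth, Lu, Myrisiotis, and Oliveira \cite{KKLMO20} fool De Morgan formulas of subquadratic size over halfspaces. Hatami, Hoza, Tal, and Tell \cite{HHTT21} fool constant-depth threshold circuits with a slightly superlinear number of wires. Chen, Tal, and Wang \cite{CTW26} prove $n^{2.5-\varepsilon}$ gate lower bounds in depth two for a function in $\mathsf{E}^{\mathsf{NP}}$.

\begin{table}[ht]
\centering\small
\caption{Generators for functions of $m$ halfspaces over $\cube n$.}\label{tab:prior}
\smallskip
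\begin{tabular}{@{}lll@{}}
\toprule
Reference & Function class & Seed length\\
\midrule
\cite{GOWZ10} & Monotone functions & $O((m\log(m/\delta)+\log n)\log(m/\delta))$\\
\cite{OST22} & Intersections & $\poly(\log m,1/\delta)\cdot\log n$\\
\cite{QYZZ26} & $k$-out-of-$m$ thresholds & $\poly(\kappa,\log m,1/\delta)\cdot\log n$\\
\midrule
\textbf{This work} & $k$-out-of-$m$ thresholds, all $k$ & $O(\log n)+\poly(\log m,1/\delta)$\\
\bottomrule
\end{tabular}
\end{table}

Chattopadhyay, Hatami, Lee, Lovett, Tal, and Viola \cite{CHLLTV26} recently obtained polylogarithmic seeds for low-degree $\F_2$-polynomials and for $\mathsf{AC}^0[\oplus]$. They proceed through exponentially small correlation bounds, which are not available for our class. Cao, Qi, and Wang \cite{CQW26} derived the rigidity of the Walsh--Hadamard matrix from \cite{Ope26}, and Wunderlich \cite{Wun26} treated sign representations of bounded height.

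Several of our ideas have earlier sources. Fefferman, Shaltiel, Umans, and Viola \cite{FSUV13} avoid a hybrid argument by producing many independent samples from one instance. Encoding a bit in the rank of a random matrix goes back to Ishai and Kushilevitz \cite{IK00}. Random low-rank matrices are sums of small-bias distributions, as in the generator of Bogdanov and Viola \cite{BV10}.

The closest precursor of \eqref{eq:intro-identity} that we know is Hrube\v{s}'s construction of subquadratic sum-of-squares formulas from anticommuting matrices \cite{Hru24}. Amortization over many copies also appears in the conditional disclosure protocols of Applebaum and Arkis \cite{AA18}, where the number of copies is doubly exponential. Measuring a term by the geometric mean of two costs is familiar from depth-two circuits for Kronecker powers \cite{AGP23}.

\subsection{Discussion and Future Directions}

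\begin{itemize}
\item Our top gate has bounded integer weights, and the seed length is polynomial in their bit length. We do not fool $\mathsf{THR}\circ\mathsf{THR}$ with unrestricted top weights. By Theorem~\ref{thm:transfer}, it would suffice to prove $\cor_\ell(f)\le\poly(\log m)\cdot\ell^{-\gamma}$ for that class, for some $\gamma>0$.
\item The dependence on $1/\delta$ is polynomial. By the discriminator lemma \cite{HMPST93}, a polylogarithmic dependence would give a language in $\mathsf{NP}$ that has no polynomial-size depth-three majority circuits.
\item The large exponent in Theorem~\ref{thm:intro-main} comes from the size $s$ in \eqref{eq:intro-identity}. It would be interesting to find the best tradeoff between $s$ and $r/s$.
\end{itemize}

\paragraph{Organization.}
Section~\ref{sec:prelim} collects definitions and states Wunderlich's theorem. Section~\ref{sec:cor} bounds the correlation of our circuits with inner product. Section~\ref{sec:lowrank} shows that low-rank differences are pseudorandom. Section~\ref{sec:prg} constructs the generator and proves the main theorem. Section~\ref{sec:identity} proves the amortized identity. The hashing lemma is proved in the appendix.

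\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

Logarithms are to base two, $[n]=\{1,\dots,n\}$, and $\ind[\cdot]$ denotes an indicator. For $x,y\in\F_2^\ell$, the inner product $\ip{x,y}$ is taken modulo two, and $H_\ell(x,y)=(-1)^{\ip{x,y}}$. For uniform $x,y$ we have $\E H_\ell(x,y)=2^{-\ell}$. The rank of an integer matrix is its rank over $\R$. The following fact is proved by expanding each matrix into rank-one terms.

\begin{fact}\label{fact:rank}
Rank is subadditive under sums and submultiplicative under entrywise products. Applying a polynomial of degree at most $e$ to each entry of a matrix of rank $R$ gives a matrix of rank at most $(1+R)^e$.
\end{fact}

\subsection{Halfspaces and Circuits}

A \emph{halfspace} is a function $\ind[w_1x_1+\dots+w_nx_n\le\theta]$ with real $w_i$ and $\theta$. More generally, for a finite set $\Sigma$, a \emph{block halfspace} on $\Sigma^N$ is a function $\ind[\varphi_1(\sigma_1)+\dots+\varphi_N(\sigma_N)\le\theta]$ with arbitrary maps $\varphi_i:\Sigma\to\R$.

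\begin{definition}
A \emph{$(\Delta,m,W)$-circuit} consists of three parts.
\begin{enumerate}
\item At the bottom there are at most $m$ halfspaces.
\item Above them there are at most $m$ \textup{\textsf{AND}} and \textup{\textsf{OR}} gates of unbounded fan-in, in at most $\Delta$ layers. Their input wires may be negated.
\item The output is $\ind[\sum_i a_iC_i\ge\theta]$, where each $C_i$ is one of these halfspaces or gates, and the $a_i$ are integers with $\sum_i|a_i|\le W$.
\end{enumerate}
Circuits over block halfspaces are defined in the same way.
\end{definition}

A $k$-out-of-$m$ threshold of halfspaces is a $(0,m,m)$-circuit. We assume throughout that $n,m\ge2$, $W\ge1$, and $0<\delta\le1/2$.

\subsection{Pseudorandomness}

A generator $G$ \emph{$\delta$-fools} $f$ if $|\E f(G(\sigma))-\E f(u)|\le\delta$, where the seed $\sigma$ and the input $u$ are uniform. It is \emph{explicit} if it is computable in time polynomial in its seed length and output length.

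We use two standard constructions \cite{Vad12}. A $5$-wise uniform string in $\cube n$ can be sampled with $O(\log n)$ bits. For $N$ a power of two, a pairwise uniform hash function $[n]\to[N]$ can be sampled with $O(\log(nN))$ bits.

\subsection{Correlation with Inner Product}

\begin{definition}\label{def:cor}
For finite sets $\mathcal X,\mathcal Y$ and $F:\mathcal X\times\mathcal Y\to[0,1]$, let
\[
\cor_\ell(F)=\max_{\alpha:\F_2^\ell\to\mathcal X,\ \beta:\F_2^\ell\to\mathcal Y}
\ \Bigl|\E_{x,y}\bigl[H_\ell(x,y)\,F(\alpha(x),\beta(y))\bigr]\Bigr|,
\]
where $x,y\in\F_2^\ell$ are uniform. For $f:\Sigma^N\to[0,1]$, let $\cor_\ell(f)$ be the maximum of this quantity over all ways of splitting the $N$ coordinates between two arguments.
\end{definition}

For a positive integer $c$, an integer matrix is \emph{$c$-small} if its rank and the absolute values of its entries are at most $2^c$. A \emph{$c$-score} is a $c$-small matrix with no zero entry. We write $\|S\|_{\max}$ for the largest absolute value of an entry of $S$.

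\begin{theorem}[{\cite[Theorem 1.2]{Wun26}}]\label{thm:wun}
There is a constant $c_0>0$ such that the following holds for all sufficiently large $\ell$. If $S$ is a $2^\ell\times2^\ell$ integer matrix without zero entries and $\Pr_{x,y}[H_\ell(x,y)S(x,y)<0]\le1/3$, then
\[
\log(2+\rank S)\cdot\log(2+\|S\|_{\max})\ge c_0\sqrt\ell .
\]
\end{theorem}

\section{Correlation Bounds for Thresholds of Halfspaces}\label{sec:cor}

This section proves the following bound. Apart from Theorem~\ref{thm:wun}, the tools are standard.

\begin{theorem}\label{thm:cor}
Every $(\Delta,m,W)$-circuit $f$ over block halfspaces satisfies, for all $\ell\ge2$,
\[
\cor_\ell(f)=O_\Delta\bigl(\log^{2\Delta+2}(m\ell)+\log W\bigr)\cdot\ell^{-1/10}.
\]
\end{theorem}

\subsection{From Constant Error to Small Correlation}

We amplify a small correlation using the signed translations of \cite{AW17} and the rational approximation of the sign function from \cite{New64,BRS95}. Both tools also appear in \cite{Wun26}.

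\begin{lemma}\label{lem:score}
Every $c$-score $S$ indexed by $\F_2^\ell\times\F_2^\ell$ satisfies $|\E[H_\ell\cdot\sgn S]|=O(c\,\ell^{-1/10})$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large and, after negating $S$ if necessary, that $\mu=\E[H_\ell\cdot\sgn S]>0$. For $u,v\in\F_2^\ell$, put
\[
S^{u,v}(x,y)=(-1)^{\ip{u,y}+\ip{x,v}+\ip{u,v}}\,S(x+u,y+v).
\]
This is again a $c$-score, and $H_\ell(x,y)S^{u,v}(x,y)=H_\ell(x+u,y+v)S(x+u,y+v)$. So for each fixed $(x,y)$ and uniform $u,v$, the sign $H_\ell(x,y)\sgn S^{u,v}(x,y)$ has mean $\mu$.

Take $q=\lceil12/\mu^2\rceil$ independent translates $S_1,\dots,S_q$. By Chebyshev's inequality, at each $(x,y)$ the inequality
\begin{equation}\label{eq:good}
H_\ell(x,y)\sum_{i=1}^q\sgn S_i(x,y)>\frac{q\mu}2
\end{equation}
fails with probability at most $4/(q\mu^2)\le1/3$. Fix the translates so that \eqref{eq:good} holds for at least two thirds of all pairs.

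Let $a=\lceil\log_9(8/\mu)\rceil$, and define integer polynomials of degree at most $e=2a(c+1)$ by
\[
\Phi(z)=\prod_{j=0}^{c}(z+2^j)^{2a},\qquad P(z)=\Phi(z)-\Phi(-z),\qquad Q(z)=\Phi(z)+\Phi(-z).
\]
For $1\le z\le2^c$, every ratio $|2^j-z|/(2^j+z)$ is at most $1$, and one of them is at most $1/3$. Thus $0\le\Phi(-z)\le9^{-a}\Phi(z)$. By symmetry, for $1\le|z|\le2^c$ we obtain
\[
Q(z)>0,\qquad |P(z)/Q(z)-\sgn z|\le2\cdot9^{-a}\le\mu/4,\qquad |P(z)|,Q(z)\le2^{(c+1)e+1}.
\]
Now define, entrywise,
\[
S^*=1+2\sum_{i=1}^qP(S_i)\prod_{j\ne i}Q(S_j).
\]
Its entries are odd integers. Wherever \eqref{eq:good} holds, $\sum_iP(S_i)/Q(S_i)$ is nonzero and has the sign of $H_\ell$, and therefore so does $S^*$.

By Fact~\ref{fact:rank}, $\rank S^*\le1+q(1+2^c)^{eq}$. Also $\|S^*\|_{\max}\le1+2q\cdot2^{((c+1)e+1)q}$. Both logarithms in Theorem~\ref{thm:wun} are thus
\[
O(ceq)=O\bigl(c^2\mu^{-2}\log(2/\mu)\bigr)=O\bigl(c^2\mu^{-5/2}\bigr).
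\]
That theorem gives $c^2\mu^{-5/2}=\Omega(\ell^{1/4})$, so $\mu=O(c^{4/5}\ell^{-1/10})$.
\end{proof}

\subsection{From Circuits to Scores}

The next lemma combines the protocol for threshold gates from \cite{Nis93} with the probabilistic polynomials of \cite{BRS91,Tar93}.

\begin{lemma}\label{lem:circuit}
Let $f$ be a $(\Delta,m,W)$-circuit over block halfspaces. Fix a split of its coordinates and maps $\alpha,\beta$ as in Definition~\ref{def:cor}. There is a random $c$-score $S$, with $c=O_\Delta(\log^{2\Delta+2}(m\ell)+\log W)$, such that for every $(x,y)$,
\[
\Pr_S\bigl[\,\ind[S(x,y)>0]\ne f(\alpha(x),\beta(y))\,\bigr]\le1/\ell .
\]
\end{lemma}

\begin{proof}
We assign a random integer matrix to each halfspace and each gate.

A halfspace becomes a comparison $u(x)\le v(y)$ of two real numbers. At most $2^{\ell+1}$ numbers occur, so we may replace them by $(\ell+1)$-bit integers in the same order. Alice and Bob find the longest common prefix by binary search, and then exchange the next bit. The search makes $O(\log\ell)$ equality tests, each using $O(\log(m\ell))$ shared random parities. The error is at most $1/(2m\ell)$. For fixed randomness, the output is a $0/1$ matrix that is a sum of at most $2^{O(\log^2(m\ell))}$ rectangles. So it is $O(\log^2(m\ell))$-small.

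A negation replaces a matrix $Z$ by $1-Z$. By De Morgan's laws it remains to treat an \textsf{OR} of $p\le4m$ inputs with matrices $Z_1,\dots,Z_p$. For each $1\le i\le\lceil\log p\rceil+1$, draw $O(\log(m\ell))$ random subsets $J\subseteq[p]$, each containing every index independently with probability $2^{-i}$. Assign to the gate the matrix
\[
1-\prod_J\Bigl(1-\sum_{j\in J}Z_j\Bigr).
\]
Consider an entry at which all $Z_j$ are correct. If they are all $0$, the result is $0$. If $w\ge1$ of them are $1$, choose $i$ with $1/4<w2^{-i}\le1/2$. A subset of density $2^{-i}$ contains exactly one of these inputs with probability at least $1/8$, and then the result is $1$. So the gate errs with probability at most $1/(2m\ell)$.

The product has $O(\log^2(m\ell))$ factors. By Fact~\ref{fact:rank}, if the inputs are $c'$-small with $c'\ge\log m$, then the gate's matrix is $O(c'\log^2(m\ell))$-small.

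Finally, we may take the top threshold $\theta$ to be an integer with $|\theta|\le W+1$. Let $S=1+2(\sum_ia_iZ_{C_i}-\theta)$, where $Z_{C_i}$ is the matrix assigned to $C_i$. Its entries are odd, it is $c$-small, and a union bound gives the claimed error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cor}]
Write $\ind[S>0]=(1+\sgn S)/2$. By Lemmas~\ref{lem:circuit} and~\ref{lem:score}, the correlation for any split and any $\alpha,\beta$ is at most $1/\ell+2^{-\ell}+O(c\,\ell^{-1/10})$.
\end{proof}

\section{Low-Rank Differences Are Pseudorandom}\label{sec:lowrank}

All matrices in this section are over $\F_2$. We rely on the following identity, whose proof is given in Section~\ref{sec:identity}.

\begin{theorem}\label{thm:identity}
Fix $\eta\in(0,1)$. For every $\ell\ge2$ there are integers $s$ and $r=r_1+r_2$ with
\[
\ell\le s\le r\le\ell^{O_\eta(1)},\qquad r/s=O_\eta(\ell^\eta),
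\]
and linear maps $A,B,A',B'$ from $\F_2^\ell$ to matrices of sizes $s\times r_1$, $r_1\times s$, $r_2\times s$, $s\times r_2$, respectively, such that
\[
A(x)B(y)+B'(y)A'(x)=\ip{x,y}\cdot I_s\qquad\text{for all }x,y\in\F_2^\ell .
\]
The integers $s$ and $r$ can be computed in time $\poly(\ell)$.
\end{theorem}

Fix $\eta,\ell,s,r$ as in the theorem, and let $\Omega=\F_2^{d\times d'}$. Let $\LL_R$ be the distribution of $UV$, where $U\in\F_2^{d\times R}$ and $V\in\F_2^{R\times d'}$ are independent and uniform. A sum of independent samples from $\LL_R$ and $\LL_{R'}$ has distribution $\LL_{R+R'}$.

Fix also $t\ge1$ and a test $F:\Omega^t\times\Omega^t\to[0,1]$. Define
\[
\acc(R)=\E F\bigl((X_1,\dots,X_t),(X_1+M_1,\dots,X_t+M_t)\bigr),
\]
where the $X_j$ are uniform, $M_j\sim\LL_R$, and all are independent. Let $\acc(\infty)$ be the expectation of $F$ on uniform inputs.

\begin{lemma}\label{lem:step}
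For every $R\ge r$, we have $|\acc(R+s)-\acc(R)|\le2\cor_\ell(F)+2^{1-\ell}$.
\end{lemma}

\begin{proof}
Alice holds $x\in\F_2^\ell$ and Bob holds $y\in\F_2^\ell$. They share independent uniform matrices
\[
U_0\in\F_2^{d\times s},\quad V_0\in\F_2^{s\times d'},\quad
U_i\in\F_2^{d\times r_i},\quad V_i\in\F_2^{r_i\times d'}\quad(i=1,2),\quad Z\in\Omega,
\]
and an independent $M'\sim\LL_{R-r}$. Without communication, they compute
\begin{align*}
X&=Z+M'+U_1V_1+U_2V_2+U_0A(x)V_1+U_2A'(x)V_0,\\
Y&=Z+U_1B(y)V_0+U_0B'(y)V_2,
\end{align*}
respectively. Expanding the products and using Theorem~\ref{thm:identity} shows that
\begin{align*}
X+Y={}&\bigl(U_1+U_0A(x)\bigr)\bigl(V_1+B(y)V_0\bigr)\\
&+\bigl(U_2+U_0B'(y)\bigr)\bigl(V_2+A'(x)V_0\bigr)+M'+\ip{x,y}\,U_0V_0 .
\end{align*}
Conditioned on $U_0$ and $V_0$, the four bracketed matrices are independent and uniform. Hence $X+Y$ has distribution $\LL_R$ if $\ip{x,y}=0$, and distribution $\LL_{R+s}$ if $\ip{x,y}=1$. Because of the mask $Z$, the matrix $X$ is uniform and independent of $X+Y$.

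The parties repeat this $t$ times with the same $x,y$ and fresh shared randomness $\rho$. This defines maps $\alpha_\rho,\beta_\rho:\F_2^\ell\to\Omega^t$ such that, for every $(x,y)$,
\[
\E_\rho F(\alpha_\rho(x),\beta_\rho(y))=p_{\ip{x,y}},\qquad\text{where }p_0=\acc(R),\ p_1=\acc(R+s).
\]
Multiply by $H_\ell(x,y)$ and average over $x,y$. Since $\Pr[\ip{x,y}=0]=\frac12+2^{-\ell-1}$, we get
\[
\Bigl|\frac{p_0-p_1}2+2^{-\ell-1}(p_0+p_1)\Bigr|\le\cor_\ell(F),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:lowrank}
We have $|\acc(r)-\acc(\infty)|\le\lceil2d/s\rceil\bigl(2\cor_\ell(F)+2^{1-\ell}\bigr)+t2^{-d}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:step} $\lceil2d/s\rceil$ times to pass from $r$ to some $R\ge2d$. A uniform $U\in\F_2^{d\times R}$ has rank $d$ except with probability at most $2^{d-R}\le2^{-d}$. For each such $U$, the product $UV$ is uniform on $\Omega$. Hence $|\acc(R)-\acc(\infty)|\le t2^{-d}$.
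\end{proof}

\section{A Pseudorandom Generator for Thresholds of Halfspaces}\label{sec:prg}

Section~\ref{sec:construction} defines a generator for functions on blocks of bits, and Section~\ref{sec:transfer} analyzes it. Section~\ref{sec:hash} reduces the number of blocks, and Section~\ref{sec:main} proves the main theorem.

\subsection{Construction of the Generator}\label{sec:construction}

Let $\Sigma=\F_2^b$ and $N=2^h$ with $h\ge1$. Given $\eta$ and $\ell$, take $r$ from Theorem~\ref{thm:identity} and set
\[
d=4rh,\qquad d'=\max\{d,\lceil2b/d\rceil\},\qquad b_i=\frac{dd'}2+i\,r(d+d')\quad(0\le i\le h).
\]
Since $rh(d+d')\le2rhd'=dd'/2$, these satisfy
\begin{equation}\label{eq:sizes}
b\le b_0\le\dots\le b_h\le dd'\le2b+d^2 .
\end{equation}
For $M\in\F_2^{d\times d'}$, let $[M]_i\in\F_2^{b_i}$ list its first $b_i$ entries in a fixed order.

\begin{definition}\label{def:generator}
Define $G_i:\F_2^{b_i}\to\Sigma^{2^i}$ as follows. The map $G_0$ outputs the first $b$ bits of its seed. For $i\ge1$, parse the seed as $(\sigma,U,V)$ with $\sigma\in\F_2^{b_{i-1}}$, $U\in\F_2^{d\times r}$, and $V\in\F_2^{r\times d'}$, and set
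\[
G_i(\sigma,U,V)=\bigl(G_{i-1}(\sigma),\ G_{i-1}(\sigma+[UV]_{i-1})\bigr).
\]
\end{definition}

The matrices of Theorem~\ref{thm:identity} appear only in the analysis. The generator uses only the number $r$.

\subsection{Fooling Functions of Small Correlation}\label{sec:transfer}

\begin{theorem}\label{thm:transfer}
The generator $G_h$ is explicit and has seed length at most $2b+\ell^{O_\eta(1)}h^2$. It fools every $f:\Sigma^N\to[0,1]$ with error
\[
O_\eta(\ell^\eta h^2)\cdot\bigl(\cor_\ell(f)+2^{-\ell}\bigr).
\]
\end{theorem}

\begin{proof}
The seed length follows from \eqref{eq:sizes}, and explicitness is clear from the recursion.

For $0\le i\le h$, let $\mathcal H_i$ be the concatenation of $2^{h-i}$ independent outputs of $G_i$. Then $\mathcal H_0$ is uniform on $\Sigma^N$, and $\mathcal H_h$ is the output of $G_h$. Fix $i\ge1$, put $t=2^{h-i}$, and define a test on $\Omega^t\times\Omega^t$ by
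\[
F(X,Y)=f\bigl(G_{i-1}([X_1]_{i-1}),G_{i-1}([Y_1]_{i-1}),\dots,G_{i-1}([X_t]_{i-1}),G_{i-1}([Y_t]_{i-1})\bigr).
\]
Each coordinate of the argument of $f$ depends only on $X$ or only on $Y$. Therefore $\cor_\ell(F)\le\cor_\ell(f)$.

For this test, $\acc(\infty)=\E f(\mathcal H_{i-1})$ and $\acc(r)=\E f(\mathcal H_i)$. Applying Lemma~\ref{lem:lowrank} and summing over $i$ bounds the total error by
\[
h\,\lceil2d/s\rceil\bigl(2\cor_\ell(f)+2^{1-\ell}\bigr)+N2^{-d}.
\]
Here $\lceil2d/s\rceil=\lceil8hr/s\rceil=O_\eta(h\ell^\eta)$. Also $d=4rh\ge h+\ell$, so $N2^{-d}\le2^{-\ell}$.
\end{proof}

\subsection{Reduction to Polynomially Many Blocks}\label{sec:hash}

The next lemma is a version of the analysis in \cite{MZ13,GOWZ10}. We prove it in Appendix~\ref{app:hash}.

\begin{lemma}\label{lem:hash}
There is a power of two $N=\poly(m/\delta)$, with $N\ge2$, such that the following holds. Let $\pi:[n]\to[N]$ be a pairwise uniform hash function, and let $y^1,\dots,y^N\in\cube n$ be $5$-wise uniform strings, all independent. Define $z\in\cube n$ by $z_i=y^{\pi(i)}_i$. Then $z$ $\delta$-fools every Boolean function of $m$ halfspaces.
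\end{lemma}

\subsection{Proof of the Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
For every constant $\Delta\ge0$, there is an explicit \prg{} that $\delta$-fools all $(\Delta,m,W)$-circuits over $\cube n$ with seed length
\[
O(\log n)+\left(\frac{\log(mW)}{\delta}\right)^{O_\Delta(1)}.
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:hash} with error $\delta/2$, and write $N=2^h$. Each string $y^j$ is generated from a seed $\sigma_j\in\Sigma=\F_2^b$, where $b=O(\log n)$. Our generator samples $\pi$, takes $(\sigma_1,\dots,\sigma_N)$ to be an independent output of $G_h$ with $\eta=1/20$, and outputs the resulting string $z$.

Let $f$ be a $(\Delta,m,W)$-circuit, and fix $\pi$. Every linear form in $z$ is a sum of $N$ terms, of which the $j$-th depends only on $\sigma_j$. So $f(z)$, as a function of $(\sigma_1,\dots,\sigma_N)$, is a $(\Delta,m,W)$-circuit over block halfspaces.

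Put $L=\log(mW)/\delta\ge2$. Then $h=O(L)$ and $\log(m\ell)=O(L\log\ell)$. By Theorems~\ref{thm:cor} and~\ref{thm:transfer}, replacing uniform seeds $\sigma_j$ by the output of $G_h$ changes $\E f(z)$ by at most
\[
O_\Delta\Bigl(\ell^{1/20}h^2\cdot\bigl(\log^{2\Delta+2}(m\ell)+\log W\bigr)\,\ell^{-1/10}\Bigr)
=O_\Delta\bigl(L^{2\Delta+4}\,\ell^{-1/40}\bigr).
\]
Choose $\ell=\lceil C_\Delta L^{40(2\Delta+5)}\rceil$ with $C_\Delta$ sufficiently large. The error is then at most $1/(2L)\le\delta/2$. Averaging over $\pi$ and using Lemma~\ref{lem:hash} gives total error at most $\delta$.

The seed length is $O(\log(nN))+2b+\ell^{O(1)}h^2=O(\log n)+L^{O_\Delta(1)}$.
\end{proof}

Theorem~\ref{thm:intro-main} is the case $\Delta=0$ and $W=m$.

\begin{corollary}\label{cor:gauss}
The same seed length suffices to $\delta$-fool $(\Delta,m,W)$-circuits on $\R^n$ under the standard Gaussian distribution.
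\end{corollary}

\begin{proof}
Let each coordinate of $Z\in\R^n$ be $q^{-1/2}$ times a sum of $q$ independent signs. By the Wasserstein form of the central limit theorem \cite{Rio09}, each $Z_i$ can be coupled with a standard Gaussian $g_i$ so that $\E(Z_i-g_i)^2=O(1/q)$. Do this independently for each $i$. Then $\E\ip{w,Z-g}^2=O(1/q)$ for every unit vector $w$.

A halfspace with normal $w$ can differ on $Z$ and $g$ only if $\ip{w,g}$ is within $q^{-1/3}$ of the threshold or $|\ip{w,Z-g}|>q^{-1/3}$. Each event has probability $O(q^{-1/3})$. For a suitable $q=O((m/\delta)^3)$, every circuit $f$ in the class therefore satisfies $|\E f(Z)-\E f(g)|\le\delta/2$. Now $f(Z)$ is a $(\Delta,m,W)$-circuit in $nq$ Boolean variables. Apply Theorem~\ref{thm:main} with error $\delta/2$.
\end{proof}

\section{The Amortized Identity}\label{sec:identity}

This section proves Theorem~\ref{thm:identity}. All matrices and ranks are over $\F_2$. We first introduce two cost measures, then decompose the identity in a fixed dimension, and finally take Kronecker powers.

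\subsection{Arrays and Their Two Costs}

An \emph{array} of \emph{length} $p$ and \emph{size} $s$ is a family $T=(T_{ij})_{i,j\in[p]}$ of $s\times s$ matrices. Let $T^{\to}$ be the $ps\times ps$ matrix with $T_{ij}$ in block $(i,j)$, and let $T^{\gets}$ be the matrix with $T_{ij}$ in block $(j,i)$. The blocks themselves are not transposed. Define
\[
\rho_1(T)=\frac{\rank T^{\to}}s,\qquad \rho_2(T)=\frac{\rank T^{\gets}}s .
\]
Let $\Id$ denote the array with $\Id_{ij}=\ind[i=j]\,I_s$. The Kronecker product of two arrays is given by $(T\otimes T')_{(i,i'),(j,j')}=T_{ij}\otimes T'_{i'j'}$. The following properties are immediate from the corresponding properties of rank.

\begin{fact}\label{fact:arrays}
\leavevmode
\begin{enumerate}
\item We have $\rank T^{\to}\le D$ if and only if $T_{ij}=A_iB_j$ for some matrices with inner dimension $D$. Likewise, $\rank T^{\gets}\le D$ if and only if $T_{ij}=B'_jA'_i$ with inner dimension $D$.
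\item Both $\rho_1$ and $\rho_2$ are subadditive under sums and multiplicative under Kronecker products.
\item Tensoring every block with the same identity matrix changes neither $\rho_1$ nor $\rho_2$.
\end{enumerate}
\end{fact}

\subsection{One Layer of the Exterior Algebra}

\begin{lemma}\label{lem:layer}
For $0\le w\le p$ there is an array $K^{w}$ of length $p$ and size $\binom pw$ with
\[
\rho_1(K^w)\le\frac{w}{p-w+1},\qquad \rho_2(\Id-K^w)\le\frac{p-w}{w+1}.
\]
In particular, $K^0=0$ and $K^p=\Id$.
\end{lemma}

\begin{proof}
Consider the $\F_2$-vector space with basis $e_J$, for $J\subseteq[p]$. Define linear maps
\[
E_i\,e_J=\ind[i\notin J]\,e_{J\cup\{i\}},\qquad D_j\,e_J=\ind[j\in J]\,e_{J\setminus\{j\}} .
\]
For $i\ne j$ these maps commute. For $i=j$, exactly one of $E_iD_i$ and $D_iE_i$ fixes $e_J$, and the other sends it to zero. Over $\F_2$ this gives
\[
E_iD_j+D_jE_i=\ind[i=j]\,I .
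\]
Let $K^w_{ij}$ be the restriction of $E_iD_j$ to the span of the $w$-element sets. It factors through the span of the $(w-1)$-element sets. The block $(\Id-K^w)_{ij}$ is the restriction of $D_jE_i$, which factors through the span of the $(w+1)$-element sets. By Fact~\ref{fact:arrays}, the two costs are at most $\binom p{w-1}/\binom pw$ and $\binom p{w+1}/\binom pw$, as claimed.
\end{proof}

\subsection{Telescoping over Layers}

\begin{lemma}\label{lem:base}
Let $a\ge1$ and $p=2^{a+1}-2$. There are arrays $T^1,\dots,T^{2a}$ of length $p$ and a common size $s_0\ge p$ such that
\[
T^1+\dots+T^{2a}=\Id,\qquad \rho_1(T^u)\,\rho_2(T^u)\le16\quad\text{for all }u .
\]
\end{lemma}

\begin{proof}
Choose layers $0=w_0<w_1<\dots<w_{2a}=p$ by
\[
w_u=2^u-1,\qquad w_{2a-u}=p-w_u\qquad(0\le u\le a).
\]
The two formulas agree at $w_a=p/2$. Let $s_0=\prod_u\binom p{w_u}$, which is at least $p$ because $w_1=1$. Extend each $K^{w_u}$ to size $s_0$ by letting its blocks act as the identity on the tensor factors that belong to the other layers. By Fact~\ref{fact:arrays}, the bounds of Lemma~\ref{lem:layer} still hold.

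Define $T^u=K^{w_u}-K^{w_{u-1}}$. These arrays sum to $K^p-K^0=\Id$. Fix $u$, and write $v=w_{u-1}$ and $w=w_u$. The first bound of Lemma~\ref{lem:layer} increases with the layer, and the second decreases. Using
\[
T^u=K^w-K^v=(\Id-K^v)-(\Id-K^w)
\]
and subadditivity, we obtain $\rho_1(T^u)\le2w/(p-w+1)$ and $\rho_2(T^u)\le2(p-v)/(v+1)$. Hence
\[
\rho_1(T^u)\,\rho_2(T^u)\le4\cdot\frac{w}{v+1}\cdot\frac{p-v}{p-w+1}.
\]
If $u\le a$, then $w=2v+1\le p/2$, so both fractions are at most $2$. The steps with $u>a$ are obtained from these by the reflection $(v,w)\mapsto(p-w,p-v)$, which exchanges the two fractions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:identity}}

\begin{proof}
Choose $a=a(\eta)$ so large that $p=2^{a+1}-2$ satisfies $8a\le p^\eta$. Take $s_0$ and the arrays $T^u$ from Lemma~\ref{lem:base}. Put
\[
\nu=\lceil\log_p\ell\rceil,\qquad s=s_0^\nu,\qquad r=s\,(8a)^\nu .
\]
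Then $\ell\le p^\nu\le s\le r\le\ell^{O_\eta(1)}$ and $r/s\le p^{\eta\nu}\le(p\ell)^\eta$.

The identity array of length $p^\nu$ and size $s$ expands as
\[
\Id=\sum_{u_1,\dots,u_\nu\in[2a]}T^{u_1}\otimes\dots\otimes T^{u_\nu}.
\]
By multiplicativity, each of the $(2a)^\nu$ terms satisfies $\rho_1\rho_2\le16^\nu$. So each has $\rho_1\le4^\nu$ or $\rho_2\le4^\nu$. Let $T$ be the sum of the terms with $\rho_1\le4^\nu$, and let $T'$ be the sum of the remaining terms. Then $T+T'=\Id$, and
\[
\rank T^{\to}+\rank (T')^{\gets}\le(2a)^\nu\cdot4^\nu\cdot s=r .
\]
By Fact~\ref{fact:arrays}, we can write $T_{ij}=A_iB_j$ and $T'_{ij}=B'_jA'_i$ with inner dimensions $r_1$ and $r_2$, where $r_1+r_2=r$. Restrict to $\ell$ of the $p^\nu$ indices, and define
\[
A(x)=\sum_ix_iA_i,\quad A'(x)=\sum_ix_iA'_i,\quad B(y)=\sum_jy_jB_j,\quad B'(y)=\sum_jy_jB'_j .
\]
Then $A(x)B(y)+B'(y)A'(x)=\sum_{i,j}x_iy_j\,(T_{ij}+T'_{ij})=\ip{x,y}\,I_s$.
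\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:hash}}\label{app:hash}

Let $f=g(f_1,\dots,f_m)$, where $g:\{0,1\}^m\to\{0,1\}$ is arbitrary. Write $f_j(x)=\ind[v_j(x)\le0]$ with $v_j(x)=\sum_iw_{ji}x_i-\theta_j$. After raising $\theta_j$ slightly, we may assume that $v_j$ does not vanish on the cube. Let $u$ be uniform on $\cube n$. For a large constant $C$, set
\[
\lambda=\frac{\delta}{Cm},\qquad \tau=\frac{\lambda^{5/2}}{m^2},\qquad K=\lceil\tau^{-2}\rceil,
\]
and let $N$ be the least power of two with $N\ge(mK)^2/\lambda$.

\paragraph{Heads and tails.}
We claim that each $v_j$ can be multiplied by a positive constant so that, for some set $\Head_j$ of at most $K$ coordinates,
\begin{equation}\label{eq:tail}
\max_{i\notin\Head_j}|w_{ji}|\le\tau,\qquad\sum_{i\notin\Head_j}w_{ji}^2\le1,\qquad\Pr[|v_j(u)|\le2\lambda]=O(\lambda).
\end{equation}
If at most $K$ weights are nonzero, put them all in $\Head_j$ and scale until $|v_j|>2\lambda$ everywhere.

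Otherwise, let $\Head_j$ index the $K$ weights of largest magnitude, and let $\omega>0$ be the least of these magnitudes. Let $\sigma$ be the Euclidean norm of the remaining weights. Scale so that $\max\{\sigma,\omega/\tau\}=1$. This gives the first two bounds in \eqref{eq:tail}.

If $\sigma=1$, the Berry--Esseen theorem applied to the tail bounds the probability in \eqref{eq:tail} by $O(\lambda+\tau)=O(\lambda)$. If $\omega=\tau$, the Littlewood--Offord--Erd\H{o}s inequality \cite{Erd45} shows that the head sum lies in any interval of length $\tau$ with probability $O(K^{-1/2})=O(\tau)$. Covering an interval of length $4\lambda$ by $O(\lambda/\tau)$ such intervals proves the claim.

\paragraph{Smooth tests.}
Let $v=(v_1,\dots,v_m)$, and let $\Psi:\R^m\to[0,1]$ be smooth, with every fourth-order partial derivative bounded by $O(\lambda^{-4})$. We show that
\begin{equation}\label{eq:smooth}
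|\E\Psi(v(z))-\E\Psi(v(u))|=O(\lambda).
\end{equation}
Let $\Head=\bigcup_j\Head_j$. The hash function $\pi$ is injective on $\Head$ except with probability at most $(mK)^2/N\le\lambda$. Fix such a $\pi$. Then $z$ is uniform on $\Head$. Conditioned on those coordinates, the sets $J_\beta=\pi^{-1}(\beta)\setminus\Head$, for $\beta\in[N]$, carry independent $4$-wise uniform strings.

Replace these strings by uniform ones, one bucket at a time. Let $Z_j=\sum_{i\in J_\beta}w_{ji}x_i$ be the contribution of the current bucket to $v_j$, and expand $\Psi$ to third order in $Z=(Z_1,\dots,Z_m)$. The polynomial part has the same expectation under both distributions. The remainder is $O(\lambda^{-4})\|Z\|_1^4=O(\lambda^{-4}m^3)\sum_jZ_j^4$, and under both distributions $\E Z_j^4\le3(\sum_{i\in J_\beta}w_{ji}^2)^2$. By pairwise uniformity and \eqref{eq:tail},
\[
\E_\pi\sum_{\beta=1}^N\Bigl(\sum_{i\in J_\beta}w_{ji}^2\Bigr)^2\le\tau^2+\frac1N\le2\tau^2 .
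\]
The total error is therefore $\lambda+O(\lambda^{-4}m^4\tau^2)=O(\lambda)$, which is \eqref{eq:smooth}.

\paragraph{Conclusion.}
Fix smooth functions $\phi,\psi:\R\to[0,1]$ such that $\phi=1$ on $(-\infty,-1]$, $\phi=0$ on $[1,\infty)$, $\psi=1$ on $[-1,1]$, and $\psi=0$ outside $[-2,2]$. Let $\widetilde g$ be the multilinear extension of $g$, and define
\[
\Psi_0(v)=\widetilde g\bigl(\phi(v_1/\lambda),\dots,\phi(v_m/\lambda)\bigr),\qquad\Psi_j(v)=\psi(v_j/\lambda)\quad(j\in[m]).
\]
The partial derivatives of $\widetilde g$ of order at most four are bounded by $16$ on $[0,1]^m$, so \eqref{eq:smooth} applies to all of these functions. For every $x\in\cube n$,
\[
|f(x)-\Psi_0(v(x))|\le\sum_{j=1}^m\Psi_j(v(x)),
\]
because the left side vanishes unless some $|v_j(x)|<\lambda$. By \eqref{eq:tail} and \eqref{eq:smooth}, the right side has expectation $O(m\lambda)$ under both $u$ and $z$. Applying \eqref{eq:smooth} to $\Psi_0$ gives $|\E f(z)-\E f(u)|=O(m\lambda)$, which is at most $\delta$ when $C$ is large enough. \qed

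\end{document}
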